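\documentclass[12pt,a4paper]{article}
\usepackage[intlimits]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\CC{\mathbb{C}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\cW{\mathcal{W}}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\la{\lambda}
\def\si{\sigma}
\def\ep{\varepsilon}
\def\ess{\mathrm{ess}}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\supp{supp}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{On Wiener's Lemma for Operators\\[2pt] with Shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Statement of the Problem \\ and Main Theorems}

This paper grew out of one step in the work of Nazaikinskii, Savin, and
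Sternin~\cite{NSS} on the index of elliptic operators with shifts. Such
an operator on a closed manifold $M$ has the form
\begin{equation}\label{eq1}
   D=\sum_{g\in\Ga}D_gT_g,
\end{equation}
where the $D_g$ are pseudodifferential operators and the $T_g$ are the
shifts by the elements of a group $\Ga$. The index formula contains the
inverse of the symbol of $D$. Ellipticity provides this inverse only in
a $C^*$-algebra, whereas the formula requires it to be a series over
$\Ga$ with summable coefficients. For $\Ga=\ZZ$ and constant
coefficients, the required statement is Wiener's $1/f$ lemma. In
\cite{NSS} it is taken from Schweitzer's theorem~\cite{Schw}, which
assumes that $\Ga$ has polynomial growth. Index theorems for more
general groups~\cite{PR,SS} avoid the issue by working with symbols
whose inverses are finite sums. This raises the question:
\textit{for which groups does Wiener's lemma hold}?

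For constant coefficients, this is the classical problem of describing
the groups for which the algebra $\ell^1(\Ga)$ is \textit{symmetric}
(see~\cite{Pal} for its history). Symmetry holds for nilpotent
groups~\cite{Hul70} and their finite extensions, even with coefficients
in a $C^*$-algebra~\cite{LP}. It fails for groups with a free
subsemigroup on two generators~\cite{Jen}, for some locally finite
groups~\cite{FRW}, for groups whose growth rate is large relative to the
number of generators~\cite{Palma}, and, by a theorem of Samei and
Wiersma~\cite{SW}, for all nonamenable groups. To our knowledge, it was
not known whether symmetry forces a finitely generated group to have
polynomial, or even subexponential, growth. The case of Grigorchuk's
group was also open, as was the question of whether symmetry always
persists with $C^*$-algebra coefficients (see~\cite{LP,FGL}).

Here we solve the problem for \textit{all} discrete groups. For a
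finitely generated group, Wiener's lemma for absolutely convergent
series is equivalent to \textit{polynomial} growth, and Wiener's lemma
for finite sums is equivalent to \textit{subexponential} growth.

\subsection{Definition of the operator algebra}

\subsubsection{The group $\Ga$}

Throughout, $\Ga$ is a discrete group with identity $e$. If $\Ga$ is
finitely generated, then $\abs g$ is the word length with respect to a
finite symmetric generating set, $B_r$ is the ball of radius $r$, and
$V(r)=\abs{B_r}$. The growth is \textit{exponential} if
$\lim V(r)^{1/r}>1$ and \textit{subexponential} otherwise.

A nontrivial group is called an \textit{ICC group} if every element
other than $e$ has an infinite conjugacy class. Groups without ICC
quotients are also known as FC-hypercentral groups. A finitely generated
group has no ICC quotient if and only if it is virtually
nilpotent~\cite{DM,McL}, and hence if and only if it has polynomial
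growth~\cite{Gro}.

\subsubsection{Crossed products}

Let $\Ga$ act by automorphisms on a nonzero unital $C^*$-algebra $A$.
The Banach $*$-algebra $\ell^1(\Ga,A)$ consists of the series
\begin{equation*}
   f=\sum_{g\in\Ga}f_gT_g,\qquad f_g\in A,\qquad
   \norm f_1=\sum_g\norm{f_g}<\infty,
\end{equation*}
with the rules $T_gT_h=T_{gh}$, $T_g^*=T_{g^{-1}}$, and $T_ga=g(a)T_g$.
It contains $\ell^1(\Ga)=\ell^1(\Ga,\CC)$ isometrically. We write
\begin{equation*}
   \rho(f)=\lim_{n\to\infty}\norm{f^n}_1^{1/n}
\end{equation*}
for the spectral radius in this algebra.

Represent $A$ faithfully on a Hilbert space $\mathcal H$. The
\textit{reduced norm} $\norm f_r$ is the norm of the matrix
$\bigl(s^{-1}(f_{st^{-1}})\bigr)_{s,t\in\Ga}$ acting on
$\ell^2(\Ga,\mathcal H)$. The supremum of the norms of $f$ in all
$*$-representations is denoted by $\norm f_{\max}$. One has
\begin{equation}\label{norms}
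   \norm{f_g}\le\norm f_r\le\norm f_{\max}\le\norm f_1 .
\end{equation}
The corresponding completions are $A\rtimes_r\Ga$ and
$A\rtimes_{\max}\Ga$. For $f\in\ell^1(\Ga)$, we always understand
$\norm f_{\max}$ as the supremum over all unitary representations of
$\Ga$.

By a \textit{decay function} we mean a nondecreasing concave function
$\psi$ on $[0,\infty)$ with $\psi(0)=0$ and $\psi(r)=o(r)$. It is
subadditive. For finitely generated $\Ga$, it defines the Banach
$*$-algebra $\ell^1_\psi(\Ga,A)$ with the norm
\begin{equation*}
   \norm f_\psi=\sum_g\norm{f_g}\,e^{\psi(\abs g)}.
\end{equation*}

\subsubsection{Pseudodifferential operators and symbols}

Let $\Ga$ act by diffeomorphisms on a closed manifold $M$ of positive
dimension. We assume that the action is \textit{topologically free},
that is, no $g\ne e$ fixes a nonempty open set pointwise. The shifts
$T_gu=(g^{-1})^*u$ are unitary on the space $L^2(M,\CC^m)$ of
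half-densities. Let $\overline\Psi$ be the norm closure of the classical
pseudodifferential operators of order zero on this space. The principal
symbol $\si$ identifies the quotient of $\overline\Psi$ by the compact
operators with $C(S^*M,\operatorname{Mat}_m(\CC))$.

By $\cW$ we denote the algebra of operators~\eqref{eq1} with
$D_g\in\overline\Psi$ and $\sum\norm{D_g}<\infty$. The \textit{symbol}
of such an operator is
\begin{equation*}
   \si(D)=\sum_g\si(D_g)T_g\in
   \ell^1\bigl(\Ga,C(S^*M,\operatorname{Mat}_m(\CC))\bigr).
\end{equation*}
It is well defined by Lemma~\ref{symb} below. A \textit{regularizer} of
$D$ is an inverse modulo compact operators. For Fredholm criteria,
see~\cite{AL,BSS}.

\subsection{Main Theorems}

\subsubsection{Notation}

A subalgebra of a unital algebra is \textit{inverse-closed} if it
contains the inverses of all its elements that are invertible in the
larger algebra. A Banach $*$-algebra is \textit{symmetric} (or
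Hermitian) if its self-adjoint elements have real spectra. The group
$\Ga$ is \textit{rigidly symmetric} if $\ell^1(\Ga,A)$, with the trivial
action, is symmetric for every $C^*$-algebra $A$. It is
\textit{quasi-Hermitian} if every self-adjoint finite sum has real
spectrum in $\ell^1(\Ga)$.

\subsubsection{Absolutely convergent series}

\begin{theorem}\label{th1}
For every discrete group $\Ga$, the following are equivalent.
\begin{enumerate}
\item[\textup{(a)}] $\Ga$ has no ICC quotient.
\item[\textup{(b)}] For every $A$ and every action, $\ell^1(\Ga,A)$ is
inverse-closed in $A\rtimes_r\Ga$.
\item[\textup{(c)}] For some $A$ and some action, $\ell^1(\Ga,A)$ is
inverse-closed in $A\rtimes_{\max}\Ga$.
\item[\textup{(d)}] $\ell^1(\Ga)$ is symmetric.
\item[\textup{(e)}] $\Ga$ is rigidly symmetric.
\end{enumerate}
If $\Ga$ is finitely generated, these conditions hold if and only if
$\Ga$ has polynomial growth.
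\end{theorem}

In particular, no group of intermediate growth has a symmetric group
algebra. Condition (a) also describes the countable groups on which all
random walks have trivial Poisson boundary, by the theorem of Frisch,
Hartman, Tamuz, and Vahidi Ferdowsi~\cite{FHTV}.

\subsubsection{Finite sums}

\begin{theorem}\label{th2}
For every discrete group $\Ga$, the following are equivalent.
\begin{enumerate}
\item[\textup{(a)}] Every finitely generated subgroup of $\Ga$ has
subexponential growth.
\item[\textup{(b)}] For every $A$ and every action, each finite sum
invertible in $A\rtimes_r\Ga$ is invertible in $\ell^1(\Ga,A)$.
\item[\textup{(c)}] For some $A$ and some action, each finite sum
invertible in $A\rtimes_{\max}\Ga$ is invertible in $\ell^1(\Ga,A)$.
\item[\textup{(d)}] $\Ga$ is quasi-Hermitian.
\end{enumerate}
\end{theorem}

For discrete groups, this replaces amenability in the theorem of Samei
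and Wiersma by a necessary and sufficient condition.

\subsubsection{Decaying coefficients}

For a group of intermediate growth, the answer depends on the rate of
decay of the coefficients.

\begin{theorem}\label{th3}
Let $\Ga$ be finitely generated, and let $\psi$ be a decay function.
\begin{enumerate}
\item If $\sum_g e^{-K\psi(\abs g)}<\infty$ for some $K>0$, then
$\ell^1_\psi(\Ga,A)$ is inverse-closed in $A\rtimes_r\Ga$ for every $A$
and every action.
\item Suppose that $\Ga$ carries a probability measure $\nu$ of finite
entropy with nontrivial Poisson boundary and
$\sum_g\nu(g)\psi(\abs g)<\infty$. Then $\ell^1_\psi(\Ga)$ is not
symmetric, and it contains an element that is invertible in
$C^*_{\max}(\Ga)$ but not in $\ell^1(\Ga)$.
\item Let $\Ga$ be the first Grigorchuk group and $\psi(r)=r^\beta$,
$0<\beta<1$. Then $\ell^1_\psi(\Ga)$ is symmetric if and only if
\begin{equation*}
   \beta\ge\beta_0=\frac{\log2}{\log\la_0}\approx0.7674,
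\end{equation*}
where $\la_0$ is the positive root of $X^3-X^2-2X-4$.
\end{enumerate}
\end{theorem}

\subsubsection{Elliptic operators}

\begin{theorem}\label{th4}
Let $\Ga$ act topologically freely on $M$.
\begin{enumerate}
\item Every Fredholm operator in $\cW$ has a regularizer in $\cW$ if and
only if $\Ga$ has no ICC quotient. For finitely generated $\Ga$, this
means polynomial growth.
\item Every Fredholm finite sum~\eqref{eq1} has a regularizer in $\cW$
if and only if all finitely generated subgroups of $\Ga$ have
subexponential growth.
\end{enumerate}
\end{theorem}

\begin{remark}
The new content is the necessity of (a) in Theorems~\ref{th1}
and~\ref{th2}, the sufficiency of (a) in Theorem~\ref{th1} for groups
that are not finitely generated, and the negative statements in
Theorem~\ref{th3}. The other sufficiency statements are essentially
known~\cite{Hul66,LP,Pyt,SSh}, and we include their short proofs.
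\end{remark}

\begin{remark}
The coefficients in~\cite{NSS} decay faster than every power of
$\abs g$. By Theorems~\ref{th2} and~\ref{th3}, the algebra of such
series is not inverse-closed for any group of exponential growth, nor
for the Grigorchuk group. We do not decide whether this particular
algebra fails for \textit{every} group of intermediate growth. For
finitely generated subgroups of compact Lie groups, which are the groups
considered in~\cite{NSS}, the negative statements already follow from
the Tits alternative and~\cite{Jen}.
\end{remark}

\section{Proof of the Main Theorems}

All negative statements come from one construction. We attach random
phases to the pairs of elements of $\Ga$. The phases make the
$C^*$-norm small, because a random matrix has small norm. They cannot
make the $\ell^1$-norms of the powers small, because the coefficients of
the powers are polynomials with integer coefficients. Both facts are
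classical in other settings. The idea of bounding spectral data in
$\ell^1(\Ga)$ from below by growth appears in~\cite{Palma}.

\subsection{Elements with large spectral radius}

\subsubsection{The growth rate of a positive function}

Let $c\colon\Ga\to[0,\infty)$ be a nonzero function with
$\sum_gc(g)\le1$. Set
\begin{equation*}
   c_n(g)=\sup\{c(x_1)\dotsm c(x_n):x_1\dotsm x_n=g\},\qquad
   Z_n=\sum_{g\in\Ga}c_n(g).
\end{equation*}
Thus each group element is counted once, with the weight of its best
factorization. Since $c_{n+k}\le c_n*c_k$, one has $Z_{n+k}\le Z_nZ_k$.
Hence the limit
\begin{equation*}
   \ga(c)=\lim_{n\to\infty}Z_n^{1/n}=\inf_nZ_n^{1/n}
\end{equation*}
exists.

\begin{proposition}\label{key}
If
\begin{equation}\label{crit}
   \ga(c)^8>32\,\norm c_\infty,
\end{equation}
then there exists a self-adjoint $h\in\ell^1(\Ga)$ such that
\begin{equation*}
   \rho(h)>\norm h_{\max}\qquad\text{and}\qquad
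   \abs{h_g}\le(c*c)(g)+(c*c)(g^{-1})\quad\text{for all }g.
\end{equation*}
\end{proposition}

The proof uses the following form of Mahler's inequality. All tori are
equipped with the Haar probability measure.

\begin{lemma}\label{mahler}
Let $P$ be a polynomial in $u_1,\dots,u_k$ with integer coefficients,
and let $t_1,\dots,t_k>0$. If the monomial $u^\kappa$ occurs in $P$,
then
\begin{equation*}
   \int_{\TT^k}\log\abs{P(t_1z_1,\dots,t_kz_k)}\,dz\ge\log t^\kappa .
\end{equation*}
\end{lemma}

\begin{proof}
The linear function $\kappa\mapsto\log t^\kappa$ attains its maximum
over the Newton polytope of $P$ at a vertex. So we may assume that
$\kappa$ is a vertex. Choose $\xi\in\ZZ^k$ such that $\kappa$ is the
only point of the polytope at which $\langle\xi,\cdot\rangle$ is
minimal. For fixed $z\in\TT^k$, the function
\begin{equation*}
   \zeta\longmapsto\zeta^{-\langle\xi,\kappa\rangle}
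   P(t_1\zeta^{\xi_1}z_1,\dots,t_k\zeta^{\xi_k}z_k)
\end{equation*}
is a polynomial whose constant term has modulus at least $t^\kappa$. By
Jensen's formula, the mean of the logarithm of its modulus over
$\abs\zeta=1$ is at least $\log t^\kappa$. It remains to integrate over
$z$ and use the invariance of the Haar measure.
\end{proof}

\subsubsection{Proof of Proposition~\ref{key}}

The set $E=\supp c$ is at most countable. For
$z=(z_{xy})\in\TT^{E\times E}$, put
\begin{equation*}
   f_z=\sum_{x,y\in E}c(x)c(y)\,z_{xy}\,T_{xy}.
\end{equation*}
The map $z\mapsto f_z\in\ell^1(\Ga)$ is continuous, and
$\norm{f_z}_1\le1$. In particular, the logarithms integrated below are
bounded above.

\medskip
1) \textit{Upper bound for the $C^*$-norm.} Let $M_z$ be the
Hilbert--Schmidt operator on $\ell^2(E)$ with entries
$\sqrt{c(x)}\,z_{xy}\sqrt{c(y)}$. In a unitary representation $\pi$ of
$\Ga$, the operator $\pi(f_z)$ is the product of the row
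$(\sqrt{c(x)}\,\pi(x))_x$, the matrix $M_z\otimes1$, and the column
$(\sqrt{c(y)}\,\pi(y))_y$. The row and the column have norm at most $1$.
Therefore
\begin{equation*}
   \norm{f_z}_{\max}\le\norm{M_z}.
\end{equation*}
Next,
\begin{equation*}
   \norm{M_z}^4\le\tr(M_z^*M_z)^2
   =\sum_{x,x',y,y'}c(x)c(x')c(y)c(y')\,
   \overline{z_{xy}}\,z_{xy'}\,\overline{z_{x'y'}}\,z_{x'y}.
\end{equation*}
A term has nonzero mean only if $x=x'$ or $y=y'$. So the mean of the sum
is at most $2\sum_xc(x)^2\le2\norm c_\infty$. By concavity of the
logarithm,
\begin{equation}\label{upper}
   \int\log\norm{M_z}\,dz\le\tfrac14\log\bigl(2\norm c_\infty\bigr).
\end{equation}

2) \textit{Lower bound for the coefficients of the powers.} Fix $n$. The
coefficient of $T_g$ in $f_z^n$ is
\begin{equation*}
   P_g(z)=\sum_{x_1y_1\dotsm x_ny_n=g}\;
   \prod_{i=1}^nc(x_i)c(y_i)\,z_{x_iy_i}.
\end{equation*}
This series converges absolutely for $\abs{z_{xy}}\le1$. We claim that
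\begin{equation}\label{coef}
   \int\log\abs{P_g(z)}\,dz\ge\log c_{2n}(g).
\end{equation}
Fix a factorization $g=x_1y_1\dotsm x_ny_n$ with all factors in $E$.
Write $z=(z',z'')$, where $z'$ consists of the finitely many variables
$z_{x_iy_i}$. Apply Jensen's formula to the polynomial
$\zeta\mapsto P_g(z',\zeta z'')$ and integrate over $z$. This gives
\begin{equation*}
   \int\log\abs{P_g(z)}\,dz\ge\int\log\abs{P_g(z',0)}\,dz'.
\end{equation*}
Now $P_g(z',0)$ is a polynomial in the quantities $c(x)c(y)z_{xy}$. Its
coefficients are nonnegative integers, so the monomial of the chosen
factorization does not cancel. By Lemma~\ref{mahler}, the last integral
is at least $\log\prod_ic(x_i)c(y_i)$. Taking the supremum over the
factorizations, we obtain~\eqref{coef}.

\medskip
3) \textit{Lower bound for the spectral radius.} Let $F$ be a nonempty
finite subset of $\supp c_{2n}$. Put $Z=\sum_{g\in F}c_{2n}(g)$ and
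$p_g=c_{2n}(g)/Z$. By concavity,
\begin{equation*}
   \log\norm{f_z^n}_1\ge\log\sum_{g\in F}\abs{P_g(z)}
   \ge\sum_{g\in F}p_g\log\frac{\abs{P_g(z)}}{p_g}.
\end{equation*}
By~\eqref{coef}, the integral of the right-hand side is at least
$\log Z$. Letting $F$ exhaust the support, we get
\begin{equation*}
   \int\log\norm{f_z^n}_1\,dz\ge\log Z_{2n}\ge2n\log\ga(c).
\end{equation*}
Along $n=2^k$, the functions $n^{-1}\log\norm{f_z^n}_1$ decrease to
$\log\rho(f_z)$. By monotone convergence,
\begin{equation}\label{lower}
   \int\log\rho(f_z)\,dz\ge2\log\ga(c).
\end{equation}

4) \textit{Passage to a self-adjoint element.} Condition~\eqref{crit}
says that
\begin{equation*}
   2\log\ga(c)>\log2+\tfrac14\log\bigl(2\norm c_\infty\bigr).
\end{equation*}
By~\eqref{upper} and~\eqref{lower}, there exists a $z$ such that $f=f_z$
satisfies
\begin{equation*}
   \rho(f)>2\norm{M_z}\ge2\norm f_{\max}.
\end{equation*}
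By Vesentini's theorem~\cite{Ves}, the function
$\zeta\mapsto\log\rho(f+\zeta f^*)$ is subharmonic. Hence
$\rho(f+\eta^2f^*)\ge\rho(f)$ for some $\eta$ with $\abs\eta=1$. The
element $h=\bar\eta f+\eta f^*$ is self-adjoint and satisfies
\begin{equation*}
   \rho(h)\ge\rho(f)>2\norm f_{\max}\ge\norm h_{\max}.
\end{equation*}
The bound on its coefficients follows from $\abs{f_g}\le(c*c)(g)$.\qed

\subsection{Three choices of the function $c$}

\subsubsection{Exponential growth}

\begin{lemma}\label{exp}
If $\Ga$ has a finitely generated subgroup of exponential growth, then
\eqref{crit} holds for some finitely supported $c$.
\end{lemma}

\begin{proof}
Take balls in this subgroup, and let $\omega=\lim V(r)^{1/r}>1$. Let
$c=V(r)^{-1}\mathbf 1_{B_r}$. Then $Z_n=V(rn)/V(r)^n$, and so
$\ga(c)=\omega^r/V(r)$. Consequently,
\begin{equation*}
   \frac{\ga(c)^8}{\norm c_\infty}=\frac{\omega^{8r}}{V(r)^7}
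   =\omega^{r+o(r)}\longrightarrow\infty
   \qquad\text{as }r\to\infty.\qedhere
\end{equation*}
\end{proof}

\subsubsection{ICC quotients}

The elements provided by the next lemma are a version of the switching
elements of~\cite{FHTV}; see also~\cite{EK}.

\begin{lemma}\label{switch}
For every finite subset $W$ of an ICC group $Q$, there exists a $q\in Q$
with $\abs{WqW}=\abs W^2$.
\end{lemma}

\begin{proof}
Suppose that $xqy=x'qy'$ for distinct pairs $(x,y),(x',y')\in W\times W$.
Then $x\ne x'$ and
\begin{equation*}
   q^{-1}(x'^{-1}x)q=y'y^{-1}.
\end{equation*}
The solutions $q$ of this equation, if there are any, form a coset of
the centralizer of $x'^{-1}x$. This centralizer has infinite index. By
B.~H.~Neumann's lemma~\cite{Neu}, a group is not a finite union of
cosets of subgroups of infinite index. So some $q$ solves none of these
finitely many equations.
\end{proof}

\begin{lemma}\label{icc}
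If $\Ga$ has an ICC quotient, then \eqref{crit} holds for some $c$.
\end{lemma}

\begin{proof}
Let $Q$ be such a quotient. It is infinite, so we can choose a set
$W_0\subset\Ga$ of $N=2^{30}$ elements with distinct images in $Q$. By
Lemma~\ref{switch}, we can successively choose $g_1,g_2,\dotsc\in\Ga$ so
that the image in $Q$ of
\begin{equation*}
   W_k=W_{k-1}\,g_k\,W_{k-1}
\end{equation*}
has $N^{2^k}$ elements. Put $g_0=e$ and
\begin{equation*}
   c=\frac1N\sum_{j\ge0}2^{-j-1}\,\mathbf 1_{W_0g_j}.
\end{equation*}
Then $\sum_gc(g)=1$ and $\norm c_\infty\le1/N$.

Let $n=2^k$. Every element of $W_k$ has the form
\begin{equation*}
   (x_1g_{j_1})(x_2g_{j_2})\dotsm(x_ng_{j_n}),\qquad x_i\in W_0,
\end{equation*}
where $j_n=0$ and each $j\in\{1,\dots,k\}$ occurs $2^{k-j}$ times among
$j_1,\dots,j_{n-1}$. Hence
\begin{equation*}
   \sum_{i=1}^n(j_i+1)=n+\sum_{j=1}^kj\,2^{k-j}\le3n,
\end{equation*}
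and $c_n\ge N^{-n}2^{-3n}$ on $W_k$. Since $\abs{W_k}\ge N^n$, we obtain
$Z_n\ge8^{-n}$. Thus
$\ga(c)^8\ge2^{-24}>2^{-25}\ge32\norm c_\infty$.
\end{proof}

\subsubsection{Random walks}

Let $\nu$ be a probability measure on $\Ga$ whose entropy
$H(\nu)=-\sum\nu(g)\log\nu(g)$ is finite. Let $X_m=Y_1\dotsm Y_m$, where
the $Y_i$ are independent with law $\nu$. We use the following results
of Kaimanovich and Vershik~\cite{KV} and Derriennic~\cite{Der}.
\begin{itemize}
\item The limit
$\mathsf h=\lim H(\nu^{*m})/m=\inf H(\nu^{*m})/m$ is positive if and
only if the Poisson boundary of $\nu$ is nontrivial.
\item The random variables $-m^{-1}\log\nu^{*m}(X_m)$ converge to
$\mathsf h$ almost surely and in $L^1$.
\end{itemize}

\begin{lemma}\label{walk}
Under the assumptions of part \textup{2} of Theorem~\textup{\ref{th3}},
inequality \eqref{crit} holds for some $c\in\ell^1_\psi(\Ga)$.
\end{lemma}

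\begin{proof}
Put $\mu=\nu^{*m}$ and
\begin{equation*}
   c(x)=\min\{\mu(x),e^{-m\mathsf h}\}\,e^{-\psi(\abs x)}.
\end{equation*}
Then $\norm c_\psi\le1$ and $\norm c_\infty\le e^{-m\mathsf h}$. Since
$\psi$ is nondecreasing and subadditive, for every $R$ we have
\begin{equation}\label{split}
   \psi(\abs{y_1\dotsm y_m})\le\psi(mR)
   +\sum_{i\colon\abs{y_i}>R}\psi(\abs{y_i}).
\end{equation}
Take $y_i=Y_i$, average, divide by $m$, and let first $m\to\infty$ and
then $R\to\infty$. This gives $\EE\,\psi(\abs{X_m})=o(m)$. Together with
the $L^1$ convergence stated above, it yields
\begin{equation*}
   \EE\log c(X_m)=-m\mathsf h+o(m).
\end{equation*}
Let $x_1,\dots,x_n$ be independent with law $\mu$, and let
$x=x_1\dotsm x_n$. Then $c_n(x)\ge\prod c(x_i)$. By concavity,
\begin{align*}
   \log Z_n\ge\log\EE\frac{c_n(x)}{\mu^{*n}(x)}
   &\ge\EE\log c_n(x)+H(\nu^{*mn})\\
   &\ge n\bigl(\EE\log c(X_m)+m\mathsf h\bigr).
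\end{align*}
Thus $\log\ga(c)\ge-o(m)$, while $\log\norm c_\infty\le-m\mathsf h$ with
$\mathsf h>0$. So \eqref{crit} holds for large $m$.
\end{proof}

\subsection{Upper bounds for the spectral radius}

\subsubsection{Reduction to an inequality}

The following standard argument goes back to Hulanicki.

\begin{lemma}\label{neumann}
Let $\mathcal B$ be $\ell^1(\Ga,A)$ or $\ell^1_\psi(\Ga,A)$, and let
$\mathcal C\subset\mathcal B$ be a subalgebra containing the finite
sums. Suppose that the spectral radius in $\mathcal B$ of each
$f\in\mathcal C$ is at most $\norm f_r$. Then each $f\in\mathcal C$
invertible in $A\rtimes_r\Ga$ is invertible in $\mathcal B$.
\end{lemma}

\begin{proof}
Approximating $f^{-1}$, choose a finite sum $b$ with $\norm{1-fb}_r<1$
and $\norm{1-bf}_r<1$. The Neumann series for $(fb)^{-1}$ and
$(bf)^{-1}$ converge in $\mathcal B$.
\end{proof}

\subsubsection{Groups without ICC quotients}

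\begin{proposition}\label{fc}
If $\Ga$ has no ICC quotient, then $\rho(f)\le\norm f_r$ for all
$f\in\ell^1(\Ga,A)$.
\end{proposition}

\begin{proof}
For a normal subgroup $N$ and a coset $C\in\Ga/N$, let
$f|_C=\sum_{g\in C}f_gT_g$. Let $\Pi_C$ be the projection onto
$\ell^2(C,\mathcal H)$. The matrix of $f|_C$ is
$\sum_{C'}\Pi_{CC'}\,f\,\Pi_{C'}$. It has one block in each block row
and each block column, so
\begin{equation}\label{coset}
   \norm{f|_C}_r\le\norm f_r.
\end{equation}
Define the norm
\begin{equation*}
   \norm f_N=\sum_{C\in\Ga/N}\norm{f|_C}_r\le\norm f_1.
\end{equation*}
We say that $N$ is \textit{admissible} if $\rho(f)\le\norm f_N$ for all
$f$. The trivial subgroup is admissible, and we have to show that $\Ga$
is. In both steps below, we fix $f$ and $\ep>0$ and write $f=f'+f''$,
where $f'$ is a finite sum and $\norm{f''}_1<\ep$.

\medskip
1) \textit{The union $N$ of a chain of admissible subgroups $N_i$ is
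admissible.} For some $i$, the cosets of $N_i$ and those of $N$ divide
$\supp f'$ into the same classes. Then $\norm{f'}_{N_i}=\norm{f'}_N$,
and hence
\begin{equation*}
   \rho(f)\le\norm f_{N_i}\le\norm f_N+2\ep .
\end{equation*}

2) \textit{Let $N$ be admissible, let $K$ be the normal subgroup of
$Q=\Ga/N$ formed by the elements with finite conjugacy classes, and let
$N'$ be the preimage of $K$ in $\Ga$. Then $N'$ is admissible.}

Write $f=\sum_ju_j$, where the $u_j$ are the finitely many nonzero
pieces $f'|_C$, $C\in\Ga/N'$, and the monomials $f''_gT_g$. This series
converges absolutely in $\ell^1(\Ga,A)$, and
\begin{equation*}
   \sum_j\norm{u_j}_r=\norm{f'}_{N'}+\norm{f''}_1\le\norm f_{N'}+2\ep.
\end{equation*}
There is a finite set $S=\{s_1,\dots,s_d\}\subset K$, containing $e$ and
invariant under conjugation in $Q$, such that the image in $Q$ of each
$\supp u_j$ lies in a translate $q_jS$. The image of the support of
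$u_{j_1}\dotsm u_{j_n}$ then lies in $q_{j_1}\dotsm q_{j_n}S^n$.

We claim that $\abs{S^n}\le(n+1)^d$; this is Dietzmann's argument. Among
the words of length $n$ in $S$ that represent a given element, take the
one with the lexicographically smallest sequence of indices. If it
contained $s_ls_i$ with $l>i$, we could replace this pair by
$s_i(s_i^{-1}s_ls_i)$ and obtain a smaller word. So the word has the
form $s_1^{n_1}\dotsm s_d^{n_d}$ with $0\le n_i\le n$, which proves the
claim.

Thus the support of $u_{j_1}\dotsm u_{j_n}$ meets at most $(n+1)^d$
cosets of $N$. By~\eqref{coset},
\begin{equation*}
   \norm{u_{j_1}\dotsm u_{j_n}}_N
   \le(n+1)^d\,\norm{u_{j_1}}_r\dotsm\norm{u_{j_n}}_r.
\end{equation*}
Summing and using the admissibility of $N$, we find
\begin{equation*}
   \rho(f)^n=\rho(f^n)\le\norm{f^n}_N
   \le(n+1)^d\bigl(\norm f_{N'}+2\ep\bigr)^n.
\end{equation*}
Take $n$th roots, let $n\to\infty$, and then let $\ep\to0$. This proves
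that $N'$ is admissible.

\medskip
By 1) and Zorn's lemma, there is a maximal admissible subgroup $N$. By
2), the group $\Ga/N$ has no finite conjugacy class other than $\{e\}$.
Since $\Ga$ has no ICC quotient, $N=\Ga$.
\end{proof}

\subsubsection{Decaying coefficients}

The next proof follows Pytlik~\cite{Pyt}.

\begin{lemma}\label{weight}
Under the assumption of part \textup{1} of Theorem~\textup{\ref{th3}},
the spectral radius $\rho_\psi(f)$ of each $f$ in $\ell^1_\psi(\Ga,A)$
is at most $\norm f_r$.
\end{lemma}

\begin{proof}
Expanding $f^n$ into monomials and using~\eqref{split}, we get
\begin{equation*}
   \norm{f^n}_\psi\le e^{\psi(nR)}\Bigl(\sum_{\abs g\le R}\norm{f_g}
   +\sum_{\abs g>R}\norm{f_g}e^{\psi(\abs g)}\Bigr)^n.
\end{equation*}
Take $n$th roots, let $n\to\infty$, and then let $R\to\infty$. This
gives $\rho_\psi(f)\le\norm f_1$. Applying this to the powers of $f$, we
see that $\rho_\psi(f)=\rho(f)$.

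Put $\theta=1/(K+1)$. By H\"older's inequality and~\eqref{norms},
\begin{equation*}
   \norm{f^n}_1\le\norm{f^n}_r^\theta\,\norm{f^n}_\psi^{1-\theta}
   \Bigl(\sum_ge^{-K\psi(\abs g)}\Bigr)^\theta.
\end{equation*}
Hence $\rho(f)\le\norm f_r^\theta\rho(f)^{1-\theta}$, and the lemma
follows.
\end{proof}

\subsubsection{Finite sums with real spectrum}

The interpolation argument in the following lemma is due to Samei and
Wiersma~\cite{SW}.

\begin{lemma}\label{real}
If a self-adjoint finite sum $h$ has real spectrum in $\ell^1(\Ga)$,
then $\rho(h)\le\norm h_r$.
\end{lemma}

\begin{proof}
Let $1<p<2$ and $1/p=1-\theta/2$. For $k\in\ell^1(\Ga)$, let
$\rho_p(k)$ be the spectral radius of convolution by $k$ on
$\ell^p(\Ga)$. The Riesz--Thorin theorem, applied to the powers of $k$,
gives
\begin{equation*}
   \rho_p(k)\le\rho(k)^{1-\theta}\norm k_r^\theta .
\end{equation*}
The spectrum of $h$ on $\ell^p(\Ga)$ is contained in its spectrum in
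$\ell^1(\Ga)$, and hence in the real interval
$I=[-\norm h_1,\norm h_1]$. Suppose that it contains a point $\la$ with
$\abs\la>\norm h_r$. By the Weierstrass theorem, for each $\ep>0$ there
is a polynomial $P$ with
\begin{equation*}
   \abs{P(\la)}\ge1,\qquad \abs P\le2\ \text{ on }I,\qquad
   \abs P\le\ep\ \text{ on }[-\norm h_r,\norm h_r].
\end{equation*}
Then $1\le\rho_p(P(h))\le2^{1-\theta}\ep^\theta$, which is false for
small $\ep$. Thus $\rho_p(h)\le\norm h_r$.

Let $s=\abs{\supp h}$. The support of $h^n$ has at most $s^n$ elements,
so $\norm{h^n}_1\le s^{n(1-1/p)}\norm{h^n*\delta_e}_{\ell^p}$. Therefore
$\rho(h)\le s^{1-1/p}\norm h_r$. It remains to let $p\to1$.
\end{proof}

\subsection{End of proof of the main theorems}

We first note two consequences of the existence of a self-adjoint
$h\in\ell^1(\Ga)$ with $\rho(h)>\norm h_{\max}$.

\medskip
(I) For every $A$ and every action, the spectral radius of $h$ in
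$\ell^1(\Ga,A)$ is again $\rho(h)$. So there is a $\la$ with
$\abs\la=\rho(h)$ such that $\la-h$ is not invertible in
$\ell^1(\Ga,A)$. On the other hand, $\la-h$ is invertible in
$A\rtimes_{\max}\Ga$ and in every unitary representation of $\Ga$, by
the Neumann series.

\medskip
(II) The algebra $\ell^1(\Ga)$ is not symmetric, and neither is
$\ell^1_\psi(\Ga)$ if it contains $h$. Indeed, by Raikov's theorem
(see~\cite{Pal}), the spectral radius of a self-adjoint element of a
symmetric unital Banach $*$-algebra equals the supremum of its norms in
$*$-representations. For our algebras, this supremum is
$\norm h_{\max}$, while the spectral radius is at least $\rho(h)$.

\subsubsection{Proof of Theorem~\ref{th1}}

Proposition~\ref{fc} and Lemma~\ref{neumann} give (a)$\Rightarrow$(b).
The implications (b)$\Rightarrow$(c) and (e)$\Rightarrow$(d) are
immediate. A self-adjoint element of a $C^*$-algebra has real spectrum,
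so (b)$\Rightarrow$(e); a nonunital $A$ is handled by adjoining a unit.

If (a) fails, then Lemma~\ref{icc} and Proposition~\ref{key} provide a
self-adjoint $h$ with $\rho(h)>\norm h_{\max}$. By (I) and (II), both
(c) and (d) fail. The statement on finitely generated groups follows
from the results of~\cite{DM,McL,Gro} quoted in Section~1.\qed

\subsubsection{Proof of Theorem~\ref{th2}}

For a finite sum $f$, inequality~\eqref{norms} gives
$\norm{f^n}_1\le\abs{(\supp f)^n}\,\norm f_r^n$. Under condition (a),
this implies $\rho(f)\le\norm f_r$, and Lemma~\ref{neumann} yields (b).
As before, (b) implies (c) and (d).

If (a) fails, then Lemma~\ref{exp} and Proposition~\ref{key} provide a
self-adjoint \textit{finite} sum $h$ with
$\rho(h)>\norm h_{\max}\ge\norm h_r$. Condition (c) fails by (I), and
condition (d) fails by Lemma~\ref{real}.\qed

\subsubsection{Proof of Theorem~\ref{th3}}

Part 1 follows from Lemmas~\ref{neumann} and~\ref{weight}. For part 2,
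apply Proposition~\ref{key} to the function $c$ from Lemma~\ref{walk}.
The bound on the coefficients shows that $h\in\ell^1_\psi(\Ga)$, and it
remains to use (I) and (II).

For part 3, we use two results on the first Grigorchuk group.
Bartholdi~\cite{Bar} proved that $V(r)\le\exp(Cr^{\beta_0})$ for some
$C$. So part 1 applies for $\beta\ge\beta_0$, and inverse-closedness in
a $C^*$-algebra implies symmetry. Erschler and Zheng~\cite{EZ}
constructed, for each $\ep>0$, a probability measure $\nu$ of finite
entropy with nontrivial Poisson boundary such that
\begin{equation*}
   \nu\{g:\abs g\ge r\}\le C_\ep r^{-\beta_0+\ep}\qquad(r\ge1).
\end{equation*}
If $\beta<\beta_0$ and $\ep<\beta_0-\beta$, then
$\sum\nu(g)\abs g^\beta<\infty$, and part 2 applies.\qed

\subsubsection{Proof of Theorem~\ref{th4}}

Let $A=C(S^*M,\operatorname{Mat}_m(\CC))$, and let $\norm\cdot_{\ess}$
be the norm modulo compact operators. The following lemma is standard
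(cf.~\cite{AL}).

\begin{lemma}\label{symb}
The symbol is a well-defined $*$-homomorphism $\cW\to\ell^1(\Ga,A)$, and
$\norm{\si(D)}_r\le\norm D_{\ess}$.
\end{lemma}

\begin{proof}
Given $\ep>0$, choose a finite set $F\subset\Ga$ with
$\sum_{g\notin F}\norm{D_g}<\ep$. The points $x\in M$ moved by all
$g\in F\setminus\{e\}$ are dense. For such an $x$, choose a smooth
function $0\le\varphi\le1$ with $\varphi(x)=1$ whose support is disjoint
from its translates by these $g$. Then the operators
$\varphi D_gT_g\varphi$, $g\in F\setminus\{e\}$, are compact. Hence
\begin{equation*}
   \norm{\si(D_e)(x,\xi)}\le\norm{\varphi D_e\varphi}_{\ess}
   \le\norm D_{\ess}+\ep .
\end{equation*}
It follows that $\norm{\si(D_e)}\le\norm D_{\ess}$. Applying this to
$DT_g^{-1}$, we see that the symbol depends only on the operator $D$. It
is a $*$-homomorphism by the change of variables formula for principal
symbols.

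The map $a\mapsto a_e$ is a faithful conditional expectation on
$A\rtimes_r\Ga$. Therefore
$\norm a_r=\lim\norm{((a^*a)^n)_e}^{1/2n}$. For $a=\si(D)$, the
inequality just proved, applied to $(D^*D)^n$, bounds this limit by
$\norm D_{\ess}$.
\end{proof}

By the lemma, the symbol extends to a unital $*$-homomorphism from the
closure of the image of $\cW$ in the Calkin algebra to $A\rtimes_r\Ga$.
So the symbol of a Fredholm operator $D\in\cW$ is invertible in
$A\rtimes_r\Ga$.

Suppose that the condition on $\Ga$ in part 1 holds, or that the
condition in part 2 holds and $D$ is a finite sum. By Theorem~\ref{th1}
or Theorem~\ref{th2}, the inverse $b=\si(D)^{-1}$ lies in
$\ell^1(\Ga,A)$. Choose $R_g\in\overline\Psi$ with $\si(R_g)=b_g$ and
$\norm{R_g}\le2\norm{b_g}$, and put $R=\sum R_gT_g\in\cW$. The operators
$DR-1$ and $RD-1$ are norm convergent series with compact coefficients.
Thus $R$ is a regularizer of $D$.

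Conversely, suppose that the condition on $\Ga$ fails. Take $h$ from the
proof of Theorem~\ref{th1} in case 1 and from the proof of
Theorem~\ref{th2} in case 2, and take $\la$ as in (I). The operator
\begin{equation*}
   D=\la-\sum_gh_gT_g\in\cW
\end{equation*}
is invertible on $L^2(M,\CC^m)$, and in case 2 it is a finite sum. The
symbol of a regularizer in $\cW$ would be an inverse of $\la-h$ in
$\ell^1(\Ga,A)$, and no such inverse exists.\qed

\end{document}
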